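# On the tail of the prior in extensive-rank symmetric matrix denoising: a sharp criterion for universality, and factorisation in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Denoising a matrix $XX^\top$ whose rank is proportional to its dimension is understood when the factor $X$ is Gaussian. A spectral method, the rotational invariant estimator (RIE), is then optimal. For other i.i.d. factors, Barbier, Camilli, Ko and Okajima conjectured a phase diagram with two regions. At low signal-to-noise ratio (SNR) the Gaussian formulas remain exact. Past a transition, $X$ can be estimated and the RIE can be beaten, but supposedly not in polynomial time.

We show that the tail of the prior governs this picture. Among all centred priors of finite variance, the low-SNR phase exists if and only if $\mathbb P(|X|\ge x)=O(x^{-4}\ln x)$. When the constant in this bound is large, it locates the transition up to absolute factors. Consequently, the conjectured formulas for the mutual information and the transition fail even for four-point priors. For regularly varying tails beyond the critical one, we give a polynomial-time algorithm that weakly recovers $X$ and strictly outperforms the RIE, at every SNR and every rank ratio.

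## I. Introduction

Many data arrays are products of unknown factors, blurred by noise. Covariance cleaning, dictionary learning and source separation are examples. One wants to know how accurately the product or the factors can be inferred, and whether this can be done efficiently. We study both questions for

$$Y=\sqrt{\lambda/N}\,XX^\top+Z. \tag{1}$$

The factor $X\in\mathbb R^{N\times M}$ has i.i.d. entries from a centred prior $P$ of unit variance. The noise $Z$ is symmetric, with independent entries $Z_{ij}\sim\mathcal N(0,1+\delta_{ij})$ for $i\le j$. The rank is extensive: $M/N\to\alpha\in(0,\infty)$.

**The well known: low rank, or Gaussian factors.** For $M=1$, the mutual information (MI) and minimum mean-square error (MMSE) are known for every prior [2]. At extensive rank they are known for the Gaussian prior [4,5], for which the RIE [3] is Bayes-optimal.

**The challenge: general priors at extensive rank.** Barbier, Camilli, Ko and Okajima [1] combined simulations and mean-field theory to propose a phase diagram for sub-Gaussian priors. In the *denoising phase* $\lambda<\lambda_c$, the MI and MMSE take their Gaussian values and $X$ cannot be estimated. In the *factorisation phase* $\lambda>\lambda_c$, one can estimate $X$ and beat the RIE, but both tasks are believed to be hard at every SNR. They conjecture formulas for the MI and for $\lambda_c$, and prove that universality eventually breaks for discrete priors.

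We determine exactly which priors have a denoising phase, and show that for a large class of priors the factorisation phase is algorithmically easy.

## II. Bayesian setting, related literature and main contributions

Rows of $X$ are written $X_i$ and columns $X_\mu$. For matrices, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the Frobenius norm and inner product. Constants $c,C>0$ do not depend on $N$ and may change from line to line. An *absolute* constant depends on no parameter. We set $\gamma=\sqrt{\lambda/N}$ and $W=Z/\sqrt N$.

### A. Bayesian matrix denoising: setting

Let $\bar F(x)=P(|X|\ge x)$, and define

$$\Theta=\sup_{x>0}\frac{x^4\bar F(x)}{\ln(e+x)},\qquad \theta=\liminf_{x\to\infty}\frac{x^4\bar F(x)}{\ln x}. \tag{2}$$

The MI density is $\iota_N=I(X;Y)/(NM)$. As in Section IV of [1], errors are measured off the diagonal, which keeps them finite for all priors. Let $S_{ij}=X_i\cdot X_j/N$ for $i\ne j$, and $S_{ii}=M/N$. We put

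$$\mathrm{MSE}(\hat S)=\frac1M\sum_{i\ne j}\mathbb E(S_{ij}-\hat S_{ij})^2,\qquad \mathrm{Ov}(\hat X)=\frac1{NM}\,\mathbb E\max_\Pi \mathrm{Tr}(X^\top\hat X\Pi).$$

Here $\Pi$ ranges over signed permutation matrices, and the columns of $\hat X$ have norm at most $\sqrt N$. The least MSE is $\mathrm{MMSE}_N$. *Factorisation* means that the overlap $\mathrm{Ov}$ stays bounded away from zero.

Let $\rho_Y$ be the free convolution of the semicircle law with the Marchenko–Pastur limit of $\sqrt\lambda XX^\top/N$. For the Gaussian prior, the MI density and MMSE converge to [4,5]

$$\iota^{\rm G}=\frac1{8\alpha}+\frac1{2\alpha}\iint\ln|x-y|\,\rho_Y(x)\rho_Y(y)\,dx\,dy,\qquad \mathrm{MMSE}^{\rm G}=\frac{1-\frac{4\pi^2}3\int\rho_Y^3}{\lambda\alpha},$$

and $\partial_\lambda\iota^{\rm G}=\mathrm{MMSE}^{\rm G}/4$. We define $\lambda_c$ as the supremum of the $\lambda$ such that $\iota_N\to\iota^{\rm G}$ on all of $[0,\lambda]$.

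Let $\Psi(r)=D(P_{\sqrt rX+G}\,\|\,P_G)$, with scalar $X\sim P$ and $G\sim\mathcal N(0,1)$. This function is convex. The mean-field value $\iota^{\rm MF}$ of [1] is the least value of

$$\frac{rq}2-\Psi(r)+\frac1{4\alpha}\ln\big(1+\lambda\alpha(1-q^2)\big) \tag{3}$$

over its stationary points. The conjecture of [1] reads

$$\lim\iota_N=\min\{\iota^{\rm G},\iota^{\rm MF}\},\qquad \lambda_c=\sup\{\lambda:\iota^{\rm G}\le\iota^{\rm MF}\}. \tag{4}$$

### B. Related works

**Extensive rank.** The potential (3) goes back to Sakata and Kabashima [7]. Semerjian [6] conjectured that the RIE is optimal for priors with all moments finite, and verified this for polynomial estimators of degree at most three. The decimation scheme of Camilli and Mézard [8] can beat the RIE, but takes exponential time. Recent work [9] treats non-Gaussian noise with an invariant signal. We know of no earlier polynomial-time method that beats the RIE in model (1).

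**Related problems and borrowed ideas.** Efficient independent component analysis is believed to need quadratically many samples for light-tailed sources [10]. Heavy-tailed sources are treated in [11] with polynomially many samples, whereas our regime corresponds to linearly many.

Enumerating seeds and growing a support are ideas from rank-one sparse PCA [12], where an uneven spike is known to help [13]. Our analysis of the growth follows the exploration method of bootstrap percolation [14]. We also use the exponential mechanism and its generalisation property [15]. The Fisher information along rotations in Section IV is a finite-dimensional analogue of Voiculescu's liberation information [16].

### C. Organization and main contributions

Section III states the results.

(i) Theorem 1 gives a necessary and sufficient condition for a denoising phase, and matching bounds on $\lambda_c$ when $\Theta$ is large. It is proved in Section IV.

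(ii) Corollary 1 disproves (4) within the class of priors considered in [1].

(iii) Theorem 2 gives polynomial-time factorisation and denoising beyond the RIE, down to the critical tail. It is proved in Section V.

Appendix A contains continuity and spectral estimates, Appendix B the rank-one estimates, and Appendix C the analysis of the growth algorithm.

## III. The phase diagram

The constants $c_0$ and $C_0$ below are absolute.

**Theorem 1.** *Let $P$ be any centred prior of unit variance, and let $\alpha,\lambda>0$.*

*(a) If $\lambda<c_0/(1+\Theta)$, then $\iota_N\to\iota^{\rm G}$ and $\mathrm{MMSE}_N\to\mathrm{MMSE}^{\rm G}$. Moreover, $\mathrm{Ov}(\hat X)\to0$ for every estimator.*

*(b) If $\Theta\ge C_0(1+\alpha+1/\lambda)$, then $\limsup\iota_N<\iota^{\rm G}$.*

Hence $\lambda_c>0$ if and only if $\bar F(x)=O(x^{-4}\ln x)$. When $\Theta\ge2C_0(1+\alpha)$, the theorem gives

$$\frac{c_0}{1+\Theta}\le\lambda_c\le\frac{2C_0}{\Theta}.$$

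The tail $\bar F$ is *regularly varying of index $a$* if $\bar F(tx)/\bar F(x)\to t^{-a}$ as $x\to\infty$, for all $t>0$.

**Theorem 2.** *Suppose that $\bar F$ is regularly varying of index $a\in(2,4]$ and that $\theta\ge C_0(\alpha+1/\lambda)$. Then a randomised algorithm, which knows $(P,\alpha,\lambda)$ and uses polynomially many real arithmetic operations, outputs $\hat X$ and $\hat S$ with*

$$\liminf\mathrm{Ov}(\hat X)>0,\qquad \limsup\mathrm{MSE}(\hat S)<\mathrm{MMSE}^{\rm G}.$$

If $a<4$ then $\theta=\infty$, so the conclusion holds for all $\alpha,\lambda>0$. These priors lie outside the assumptions of [1,6], and the theorem shows that the hardness predictions do not survive without such assumptions. The next result concerns finitely supported priors.

**Corollary 1.** *For all $\alpha>0$ and $\eta\in(0,1/2)$ there is a symmetric four-point prior for which (4) predicts $\lambda_c\ge1/2$, while in fact $\lambda_c\le\eta$. The formula (4) for the MI fails at $\lambda=1/2$.*

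*Proof.* Put total mass $t^{-3}$ on $\pm t$, and the rest on $\pm b$, with $b$ fixed by the variance. Then $\Theta\to\infty$ as $t\to\infty$. By Theorem 1(b), for large $t$ we have $\limsup\iota_N<\iota^{\rm G}$ at every $\lambda\ge\eta$.

These priors converge in quadratic Wasserstein distance to the Rademacher prior. For the latter, bounding $D$ by $\ln(1+\chi^2)$ gives $\Psi(r)\le\ln\cosh r\le r^2/2$. The scalar form of (A1) below then yields $\Psi(r)\le r^2/2+o_t(1)$ uniformly on $[0,1]$.

At a stationary point of (3) we have $q=2\Psi'(r)\in[0,1]$. By convexity,

$$rq/2-\Psi(r)\ge q^2/4-\Psi(q/2)\ge q^2/8-o_t(1).$$

The last term of (3) is at least $\frac1{4\alpha}\ln(1+\lambda\alpha)-\lambda q^2/4$. So at $\lambda=1/2$,

$$\iota^{\rm MF}\ge\tfrac1{4\alpha}\ln(1+\lambda\alpha)-o_t(1).$$

The semicircle uniquely maximises $\iint\ln|x-y|$ at given mean and variance. The law $\rho_Y$ has variance $1+\lambda\alpha$ and a non-zero third cumulant, so $\iota^{\rm G}<\frac1{4\alpha}\ln(1+\lambda\alpha)$. Thus $\iota^{\rm MF}>\iota^{\rm G}$ at $\lambda=1/2$ for large $t$. ∎

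**Summary and phase diagram.** The results separate three kinds of tails.

| Tail | Denoising phase | Polynomial-time factorisation |
|---|---|---|
| $O(x^{-4}\ln x)$, e.g. sub-Gaussian, or Student with $\nu\ge4$ | exists | impossible at low SNR |
| $\sim\theta x^{-4}\ln x$, with $\theta\ge2C_0(1+\alpha)$ | exists | for $\lambda\ge2C_0/\theta$ |
| regularly varying, $a>2$, $\theta=\infty$, e.g. Student with $2<\nu<4$ | absent | for every $\lambda>0$ |

In the middle row, if also $\Theta\le2\theta$, the statistical and algorithmic thresholds are within an absolute factor of each other.

## IV. Prior universality and its breaking

### A. The MI deficit as a distance to rotational invariance

Call a centred unit-variance prior *tame* if it has a compactly supported $C^1$ density $p$ with $\int p'^2/p<\infty$. Let $\bar Y=OYO^\top$, with $O$ Haar distributed on $SO(N)$, and set $D_N=D(P_Y\|P_{\bar Y})$.

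**Lemma 1** (Appendix A).

*(i) For each $\varepsilon>0$, $X\sim P$ can be coupled to a tame $X'$ with $\mathbb E(X-X')^2\le\varepsilon^2$ and $\Theta'\le C(1+\Theta)$, where $C$ is absolute.*

*(ii) Under this coupling, $\mathbb E\|S-S'\|^2\le2M\varepsilon^2$ and $\limsup|\iota_N-\iota_N'|\le2\varepsilon\sqrt{\lambda/\alpha}$.*

*(iii) For a tame prior, $\iota_N=\iota^{\rm G}-D_N/(NM)+o(1)$.*

We use the log-Sobolev inequality on $SO(N)$ and the transport inequality that it implies [18, Sec. 4.4]. For a probability density $f$, a function $g$ that is Lipschitz in the Frobenius distance, and an absolute $C$,

$$\int f\ln f\le\frac CN\sum_{i<j}\int\frac{(\partial_{ij}f)^2}f,\qquad \Big(\int gf-\int g\Big)^2\le\frac CN\,\mathrm{Lip}(g)^2\int f\ln f. \tag{5}$$

Here $\partial_{ij}$ differentiates along the rotation of the $(i,j)$ plane.

We also use the Bai–Yin theorem [19]. For a bounded prior, with probability tending to one, the spectrum of $XX^\top/N$ lies within $o(1)$ of $[(\sqrt\alpha-1)_+^2,(\sqrt\alpha+1)^2]$. Furthermore, $\|W\|_{\rm op}\le2+o(1)$. Both upper edges have exponentially small tails [20].

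### B. Universality at low SNR: proof of Theorem 1(a)

Revealing all columns but one reduces (1) to the rank-one model $Y^1=\gamma xx^\top+Z$.

**Lemma 2** (Appendix B). *There is an absolute $c_1>0$ such that the following holds for $\lambda<c_1/(1+\Theta)$.*

*(i) If $u_1,\dots,u_M$ lie in the unit ball and are computed from $Y^1$ and independent randomness, then $\mathbb E\max_\nu(x\cdot u_\nu)^2=o(N)$, uniformly over such lists.*

*(ii) Let $P$ be tame, and let $g$ be bounded with $\mathbb Eg(X)=\mathbb EXg(X)=0$. If $|J|=\lfloor\delta N\rfloor$ and $j\notin J$, then*

$$\limsup_N\mathbb E\big(\mathbb E[g(x_j)\mid Y^1,x_J]\big)^2\le C_g\,\delta^{3/2},$$

*with $C_g$ independent of $\delta$.*

Applying (i) to each column of $X$, with the columns of $\hat X/\sqrt N$ as the list, gives $\mathrm{Ov}(\hat X)\to0$.

By Lemma 1, it remains for the MI to show $D_N=o(N^2)$ for a tame prior with $\lambda<c_1/(1+\Theta)$. Let $\varphi(x)=p'(x)/p(x)+x$, applied entrywise. Then $\varphi\in L^2(P)$ and $\mathbb E\varphi=\mathbb EX\varphi=0$.

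Conjugating $Y$ by a rotation amounts to rotating the rows of $X$. So, up to sign, the logarithmic derivative of the density of $Y$ along the $(i,j)$ rotation is

$$\mathbb E\big[X_i\cdot\varphi(X_j)-X_j\cdot\varphi(X_i)\mid Y\big].$$

Choose $g$ as in Lemma 2(ii) with $\mathbb E(\varphi-g)^2\le\varepsilon$. Apply the first inequality in (5) on each conjugacy orbit. Since the rows are exchangeable,

$$D_N\le CN\Big(M\varepsilon+\mathbb E\big(\mathbb E[X_1\cdot g(X_2)\mid Y]\big)^2\Big). \tag{6}$$

Now reveal the rows $X_J$, where $|J|=\lfloor\delta N\rfloor$. Let $G_{j\mu}=\mathbb E[g(X_{j\mu})\mid Y,X_J]$ for $j\notin J$. Jensen's inequality and the bound on $\|X\|_{\rm op}$ give

$$|J|(N-|J|)\,\mathbb E\big(\mathbb E[X_1\cdot g(X_2)\mid Y]\big)^2\le\mathbb E\|X_JG^\top\|^2\le CN\,\mathbb E\|G\|^2+o(1).$$

Revealing also the columns other than $\mu$ can only increase $\mathbb EG_{j\mu}^2$. By Lemma 2(ii), this quantity is therefore at most $C_g\delta^{3/2}+o(1)$. Substituting in (6),

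$$\limsup D_N/(NM)\le C(\varepsilon+C_g\delta^{1/2}).$$

Let $\delta\to0$ and then $\varepsilon\to0$. This proves $\iota_N\to\iota^{\rm G}$.

Finally, vary the SNR of the off-diagonal entries only. The MI density is concave in this SNR, with derivative $\mathrm{MMSE}_N/4$ [22]. The diagonal contributes $o(1)$, by Appendix A. Derivatives of concave functions converge wherever the limit is differentiable, so $\mathrm{MMSE}_N\to\mathrm{MMSE}^{\rm G}$. ∎

### C. Breaking of universality: proof of Theorem 1(b)

The idea is that the positions and signs of the large entries of $X$ have little entropy, yet correlate strongly with $Y$.

Choose $t$ such that $\rho=\bar F(t)$ satisfies

$$\rho t^4\ge\tfrac12C_0(1+\alpha+1/\lambda)\ln(e+t).$$

Let $Q_{i\mu}$ be $\mathrm{sign}(X_{i\mu})\mathbf 1(|X_{i\mu}|\ge t)$ minus its mean. Since $\rho\ge t^{-4}$, the entropy of $Q$ obeys

$$\mathcal H(Q)\le NM\rho\ln(2e/\rho)\le6NM\rho\ln(e+t).$$

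Take a tame $X'$ so close to $X$ that $\mathbb EX'_{i\mu}Q_{i\mu}\ge\rho t/2$. Let $Y'$ and $D_N'$ refer to it. If $A$ is the off-diagonal part of $QQ^\top/N$, then for large $N$

$$\mathbb E\|A\|^2\le M\rho^2,\qquad \mathbb E\langle Y'/\sqrt N,A\rangle\ge\sqrt\lambda\,M\rho^2t^2/5.$$

Condition on $Q$ and on the spectrum of $Y'$. By the chain rule, the average divergence of the conditional law of $Y'$ from the uniform law on its orbit is at most

$$D(P_{Y',Q}\,\|\,P_{\bar Y'}\otimes P_Q)=D_N'+I(Y';Q)\le D_N'+\mathcal H(Q).$$

Because $\mathrm{Tr}A=0$, the function $O\mapsto\langle OY'O^\top/\sqrt N,A\rangle$ has Haar mean zero. Its Lipschitz constant is at most $2\kappa\|A\|$, where $\kappa=\|Y'/\sqrt N-\alpha\sqrt\lambda I\|_{\rm op}$. By Bai–Yin, for large $N$,

$$\mathbb E\kappa^2\|A\|^2\le C\big(1+\lambda(1+\alpha)\big)M\rho^2,$$

with $C$ absolute. The second inequality in (5) and Cauchy–Schwarz now give

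$$D_N'+\mathcal H(Q)\ge c\,NM\,\frac{\rho^2t^4}{1+\alpha+1/\lambda}\ge\frac{cC_0}2\,NM\rho\ln(e+t),$$

with $c$ absolute. If $cC_0\ge14$, then $D_N'\ge NM\rho$. This bound does not depend on $X'$, so Lemma 1 yields $\limsup\iota_N\le\iota^{\rm G}-\rho$. ∎

## V. Factorisation and denoising in polynomial time

Throughout this section the hypotheses of Theorem 2 hold. Take three disjoint blocks $I_1,I_2,I_3$ of $n_1=\lfloor N/3\rfloor$ rows. The first produces candidate directions, the second selects among them, and the third improves the RIE. Write $X^{(1)}$ for the rows in $I_1$.

### A. Growing a column from its largest entries

Suppose we know about $N\bar F(y)$ rows whose entry in column $\mu$ has size $y$, together with their signs. Summing the corresponding columns of $Y$ gives a noisy observation of $X_{i\mu}$ for every other row $i$. For entries of size $y/2$, its SNR is of order $y^4\bar F(y)/(\alpha+1/\lambda)$. These entries can be identified once this SNR exceeds a multiple of $\ln y$. The level can then be halved repeatedly.

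First conjugate $Y_{I_1I_1}$ by the orthonormal vectors $(e_{2i-1}-e_{2i})/\sqrt2$. This gives a model $\gamma XX^\top+Z$ with $n\sim N/6$ rows and a *symmetric* prior. The new tail is asymptotic to $2^{1-a/2}\bar F$ [21], so $\theta$ decreases by at most a factor of two. In this subsection and in Appendix C, the notation refers to the new model.

Fix constants $p\in(2,a)$, an integer $\ell$, a large $k_*$, and a large power of two $y_*$, as specified in Appendix C. Set

$$\Delta=n^{1/p},\qquad k(y)=\lfloor n\bar F(y)/(100\ell)\rfloor.$$

Let $y_0$ be the largest power of two with $k(y_0)\ge k_*$. The levels are $y_j=2^{-j}y_0$, down to $y_*$, and $k_j=k(y_j)$.

**Algorithm 1.** Keep only the rows with $Y_{ii}\le\gamma(M+\Delta^2/2)$. Perform the following run for every signed seed set of at most $8n\bar F(y_0)$ rows, and every sequence $b_j\in\{1,1.01,\dots,2\}$. The seed rows count as selected at stage $0$.

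1. At stage $j$, split the first $\ell k_j$ rows selected at that stage into groups $A_j^1,\dots,A_j^\ell$ of size $k_j$. Abort if there are too few.
2. If $y_j=y_*$, output $k_j^{-1/2}\sum_{l\in A_j^1}\sigma_le_l$, where $\sigma_l$ is the sign attached to row $l$.
3. Otherwise, for each kept row $i$ not yet selected, compute
$$\hat\xi_i^g=\frac1{\gamma k_jb_jy_j}\sum_{l\in A_j^g}\sigma_lY_{il},\qquad g\le\ell.$$
Select $i$ at stage $j+1$, with sign $\sigma_i$, if $\sigma_i\hat\xi_i^g\in[1.25\,y_{j+1},\,1.75\,y_{j+1}]$ for all $g$.

The seeds have bounded size and there are $O(\ln N)$ levels, so the number of runs is polynomial. Let $\mathcal L$ consist of the zero vector and the outputs, mapped back isometrically to $\mathbb R^{I_1}$.

**Proposition 1** (Appendix C). *There is $\kappa>0$ such that, for large $N$ and each $\mu$, with probability at least $3/4$ some $u\in\mathcal L$ satisfies $u\cdot X_\mu^{(1)}\ge\kappa\sqrt N$.*

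### B. Extracting orthonormal directions

The list also contains duplicates and failed runs. We sort it using the non-Gaussianity of fresh rows. For a unit vector $u\in\mathbb R^{I_1}$ and $i\notin I_1$, let

$$h_i(u)=\sum_{l\in I_1}Y_{il}u_l=X_i\cdot v(u)+z_i,\qquad v(u)=\gamma X^{(1)\top}u.$$

Given the variables of block 1, the $h_i(u)$ are i.i.d., $z_i$ is standard normal, and the variance of $h_i(u)$ is $\sigma^2(u)=1+\|v(u)\|^2$. For a constant $T$ chosen below, put

$$f(h)=\frac{h^3}{(T^2+h^2)^2},\qquad \Gamma(u)=\mathbb E\big[h_i(u)f(h_i(u))\mid\text{block 1}\big]\in[0,1].$$

Let $\hat\Gamma(u)$ be the corresponding empirical average over $i\in I_2$.

Choose $\delta\le\alpha/2$ so small that, with probability tending to one, every subspace $E$ of dimension at most $2\delta N$ satisfies

$$\|P_EX^{(1)}\|^2\le\kappa^2NM/40.$$

This is possible by splitting $X$ into a bounded part, of operator norm $O(\sqrt N)$, and a remainder of small mean square. At most $M/10$ columns then have $\|P_EX_\mu^{(1)}\|\ge\kappa\sqrt N/2$.

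Let $E_0$ be the span of the eigenvectors of $Y_{I_1I_1}/\sqrt N$ with eigenvalue above $L$. With probability tending to one, $\dim E_0\le\sqrt\lambda M/(L-3)$. Fix $L$ so that this is at most $\delta N$. Every unit vector $u\perp E_0$ satisfies

$$\sigma^2(u)\le\bar\sigma^2:=1+\sqrt\lambda\,\big(L+\|W_{I_1I_1}\|_{\rm op}\big). \tag{7}$$

The variable $\bar\sigma$ has bounded moments. Outside an exponentially rare event, $\bar\sigma^2\le\sigma_0^2:=1+\sqrt\lambda(L+3)$.

**Algorithm 2.** For $t=1,\dots,m=\lfloor\delta N\rfloor$, project every element of $\mathcal L$ orthogonally to $E_0+\mathrm{span}(u_1,\dots,u_{t-1})$. Normalise the non-zero projections. Draw $u_t$ among these candidates with probability proportional to $e^{\beta\hat\Gamma}$, where $\beta=\ln^2N$.

**Lemma 3.** *One can fix $T$ so that $\mathbb E\,\Gamma(u_t)\ge7\sigma_0^4/T^4$ for all $t\le m$ and all large $N$.*

*Proof.* By Proposition 1 and Markov's inequality, with probability at least $1/2$ the list serves at least half of the columns. So, with probability at least $1/3$, every step has a candidate $u$ and a column $\mu$ with $v_\mu(u)\ge\kappa\sqrt\lambda/2$ and $\sigma(u)\le\sigma_0$.

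Apply Chebyshev's inequality to $h_i(u)-v_\mu X_{i\mu}$, which is independent of $X_{i\mu}$. For $T\ge\sigma_0$ this gives

$$\Gamma(u)\ge\tfrac14\,\mathbb P\big(|h_i(u)|\ge T\mid\text{block 1}\big)\ge\tfrac18\bar F\big(6T/(\kappa\sqrt\lambda)\big).$$

Since $x^4\bar F(x)\to\infty$, we can fix $T$ so that the candidate $u_t^*$ maximising $\Gamma$ has $\mathbb E\,\Gamma(u_t^*)\ge8\sigma_0^4/T^4$.

It remains to control the repeated use of block 2. Replacing one of its rows by an independent copy changes $\hat\Gamma$ by at most $1/n_1$. The law of each draw then changes by $O(\beta^2/N^2)$ in relative entropy. By the chain rule and Pinsker's inequality, the law of the whole sequence of draws changes by $O(\beta/\sqrt N)$ in total variation. Hence

$$|\mathbb E\,\hat\Gamma(u)-\mathbb E\,\Gamma(u)|=O(\beta/\sqrt N)$$

for any $u$ determined by block 1 and the draws. This applies to both $u_t$ and $u_t^*$. Finally, the Gibbs variational principle gives $\mathbb E\hat\Gamma(u_t)\ge\mathbb E\hat\Gamma(u_t^*)-\beta^{-1}\ln|\mathcal L|$, and the last term vanishes. ∎

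### C. Factorisation

Let $U=(u_1,\dots,u_m)$, and let $\hat X$ be $\sqrt N\,U$ padded with zeros.

If $h$ is centred Gaussian with variance at most $\sigma_0^2$, then $\mathbb E\,hf(h)\le3\sigma_0^4/T^4$. By Lindeberg's theorem, there is $\eta>0$ such that $\sigma(u)\le\sigma_0$ and $\max_\mu|u\cdot X^{(1)}_\mu|\le\eta\sqrt N$ imply $\Gamma(u)\le4\sigma_0^4/T^4$. By Lemma 3, the expected number of indices $t$ with $|u_t\cdot X_\mu^{(1)}|>\eta\sqrt N$ for some $\mu$ is therefore at least $cN$.

The non-zero $u_t$ are orthonormal, so column $\mu$ accounts for at most $\|X^{(1)}_\mu\|^2/(\eta^2N)$ of these indices. Columns with $\|X_\mu^{(1)}\|^2>N$ account for $o(N)$ of them in expectation, by the law of large numbers in $L^1$. Every other column accounts for at most $\eta^{-2}$.

In expectation, at least $c\eta^2N-o(N)$ distinct columns can thus be matched to distinct vectors $u_t$. Signs make all remaining pairs contribute non-negatively. Hence $\liminf\mathrm{Ov}(\hat X)>0$.

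### D. Outperforming the RIE

Replace the diagonal of $Y/\sqrt N$ by $\sqrt\lambda M/N$ plus fresh noise. The result is $\tilde Y=\sqrt\lambda S+\tilde W$, where $\tilde W$ has the law of $W$ and agrees with it off the diagonal.

**Lemma 4** (Appendix A). *For every prior and every $\varepsilon>0$, there is a smooth compactly supported function $\Xi$ with*

$$\limsup M^{-1}\mathbb E\|S-\Xi(\tilde Y)\|^2\le\mathrm{MMSE}^{\rm G}+\varepsilon.$$

We now build a matrix that correlates with $S$ but is orthogonal to every function of $\tilde Y$. Let $H=Y_{I_3I_1}U$, and define

$$B=\frac1N\big(f(H)H^\top-Hf(H)^\top\big),\qquad A=[B,\mathrm{cl}(\tilde Y)].$$

Here $f$ acts entrywise, and $B$ is extended by zero outside $I_3\times I_3$. The map $\mathrm{cl}$ clips eigenvalues at $\pm\big(3+\sqrt\lambda(2+\sqrt\alpha)^2\big)$. Since $\Xi(\tilde Y)$ commutes with $\mathrm{cl}(\tilde Y)$, we have $\langle\Xi(\tilde Y),A\rangle=0$.

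Given $U$ and block 1, the rows of $H$ are i.i.d. and centred, with covariance at most $\bar\sigma^2I$ by (7). As $f$ is bounded, $\mathbb E\|B\|^2=O(N)$. Hence $\mathbb E\|A\|^2\le C_2N$ for some constant $C_2$.

Next, $\langle S,A\rangle=\mathrm{Tr}([\mathrm{cl}(\tilde Y),S]B)$. Take $S'$ as in Lemma 1 and put $\tilde Y'=\sqrt\lambda S'+\tilde W$. Outside an exponentially rare event, $\mathrm{cl}(\tilde Y')=\tilde Y'$, and then

$$[\mathrm{cl}(\tilde Y),S]-[\tilde W,S]=[\mathrm{cl}(\tilde Y)-\tilde W,\,S-S']+[\mathrm{cl}(\tilde Y)-\mathrm{cl}(\tilde Y'),\,S'].$$

Clipping is $1$-Lipschitz in Frobenius norm. The left side thus has mean square at most $CM\varepsilon^2+o(1)$, with $C$ independent of $\varepsilon$. As $\varepsilon$ is arbitrary and $B$ is antisymmetric,

$$\mathbb E\langle S,A\rangle=-2\sum_{i,l,j}\mathbb E\,S_{il}\tilde W_{lj}B_{ji}+o(N).$$

Only terms with $i\ne j$ in $I_3$ and $l\in I_1$ survive, because for the other $l$ the noise $\tilde W_{lj}$ is independent of $(S,B)$. Integrate by parts in $Z_{jl}$, using

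$$\frac{\partial B_{ji}}{\partial Z_{jl}}=\frac1N\sum_t\big(f'(H_{jt})H_{it}-f(H_{it})\big)U_{lt},\qquad \sum_{l\in I_1}S_{il}U_{lt}=\frac{X_i\cdot v(u_t)}{\sqrt{\lambda N}}.$$

Conditionally on $U$ and block 1, for $u_t\ne0$,

$$\mathbb E[(X_i\cdot v(u_t))H_{it}]=\sigma^2(u_t)-1,\qquad \mathbb E[(X_i\cdot v(u_t))f(H_{it})]=\Gamma(u_t)-\mathbb Ef'(H_{it}).$$

Therefore

$$\mathbb E\langle S,A\rangle=\frac{2n_1(n_1-1)}{\sqrt\lambda\,N^2}\sum_{t\le m}\mathbb E\big[\Gamma(u_t)-\sigma^2(u_t)f'(H_{it})\big]+o(N). \tag{8}$$

Each summand is a Stein discrepancy, which would vanish for a Gaussian prior. Since $f'(h)\le3h^2/T^4$, Lemma 3 bounds it below by $4\sigma_0^4/T^4-o(1)$. Thus $\mathbb E\langle S,A\rangle\ge c_2N$ for some $c_2>0$.

The estimator $\hat S=\Xi(\tilde Y)+(c_2/C_2)A$ then satisfies

$$\mathbb E\|S-\hat S\|^2\le\mathbb E\|S-\Xi(\tilde Y)\|^2-c_2^2N/C_2.$$

Taking $\varepsilon<c_2^2/(C_2\alpha)$ in Lemma 4 completes the proof of Theorem 2. ∎

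## VI. Conclusion and perspectives

The tail $x^{-4}\ln x$ is the boundary for the existence of the denoising phase. For regularly varying tails beyond it, both factorisation and denoising beyond the RIE take polynomial time at every SNR. Rare large entries also affect bounded priors: they can lower the transition by an arbitrary factor while barely changing the mean-field potential.

We have not found the exact value of $\lambda_c$, or the MI beyond it. Our algorithm has a large polynomial running time and a small guaranteed gain, and we do not claim that it is Bayes-optimal. We prove no computational lower bound for light tails. A natural next step is to use its output to initialise message passing, and to determine when this reaches the MMSE.

## Appendix A: Continuity in the prior and risk of the RIE

**Proof of Lemma 1.** (i) Standardise $X\mathbf 1(|X|\le K)+\eta U$, where $U$ is independent with density proportional to $(1-u^2)_+^2$. For large $K$ and small $\eta$, the result is tame, close to $X$, and satisfies $|X'|\le2|X|+2$. The last inequality gives the bound on $\Theta'$.

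(ii) The first bound follows from $\mathbb E(X_1X_2-X_1'X_2')^2\le2\varepsilon^2$ for independent coupled pairs.

For the second we use Wasserstein continuity of the entropy, as in [17]. Let $A_t$ interpolate linearly between random symmetric matrices $A$ and $A'$, independent of $Z$. Then

$$\partial_t\mathcal H(A_t+Z)=\tfrac12\mathbb E\big\langle A'-A,\,\mathbb E[Z\mid A_t+Z]\big\rangle,$$

and so

$$|\mathcal H(A+Z)-\mathcal H(A'+Z)|\le N\big(\mathbb E\|A-A'\|^2\big)^{1/2}. \tag{A1}$$

As $\mathbb E|Y_{ii}|=O(\sqrt N)$, the diagonal carries information $O(N\ln N)$. The off-diagonal entries carry $\mathcal H(\sqrt{\lambda N}S+Z)-\mathcal H(Z)$. Apply (A1) to this expression.

(iii) The density of $\bar Y$ is invariant under conjugation, so $D_N=\mathcal H(\bar Y)-\mathcal H(Y)$. Couple $\gamma OXX^\top O^\top$ with its Gaussian counterpart by giving them the same Haar eigenvectors and ordering their eigenvalues. By the Marchenko–Pastur and Bai–Yin theorems, their mean-square distance is $o(N^2)$. By (A1), $\mathcal H(\bar Y)$ differs from its Gaussian value by $o(N^2)$. ∎

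**Proof of Lemma 4.** By Lemma 1(ii) and the Hoffman–Wielandt inequality, the empirical law of the eigenvalues $y_k$ of $\tilde Y$ converges to $\rho_Y$. Gaussian integration by parts gives

$$\sqrt\lambda\,\mathbb E\langle S,\Xi(\tilde Y)\rangle=\mathbb E\sum_ky_k\Xi(y_k)-\frac1N\mathbb E\sum_{k,l}\frac{\Xi(y_k)-\Xi(y_l)}{y_k-y_l}+O(1).$$

Let $\mathsf h(x)=2\,\mathrm{P.V.}\!\int\rho_Y(y)/(x-y)\,dy$, and let $\Xi^*(x)=(x-\mathsf h(x))/\sqrt\lambda$ be the RIE shrinkage. We have $\mathbb E\|S\|^2/N\to\alpha+\alpha^2$, together with the standard identities

$$\int x^2\rho_Y=1+\lambda(\alpha+\alpha^2),\qquad\int x\,\mathsf h\,\rho_Y=1,\qquad\int\mathsf h^2\rho_Y=\frac{4\pi^2}3\int\rho_Y^3.$$

The normalised risk therefore tends to $\mathrm{MMSE}^{\rm G}+\alpha^{-1}\int(\Xi-\Xi^*)^2\rho_Y$. Approximate $\Xi^*$ in $L^2(\rho_Y)$. ∎

## Appendix B: Rank-one estimates

**The scalar channel.** We first show that

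$$\Psi(r)\le C(1+\Theta)r^2\quad\text{for all }r>0, \tag{B1}$$

with $C$ absolute. Put $\Theta_1=e^2+\Theta$. For $r\ge1/\Theta_1$, use $\Psi(r)\le r/2$.

For smaller $r$, let $t^2=\ln(1/r)/(2r)$, so that $t^2\ge1/r$. Let $X_1,X_2$ be independent copies of $X$ conditioned on $|X|<t$. Convexity of relative entropy and the bound $D\le\chi^2$ give

$$\Psi(r)\le\mathbb Ee^{rX_1X_2}-1+\tfrac r2\,\mathbb E[X^2;|X|\ge t].$$

Integrating the tail, $\mathbb E[X^2;|X|\ge t]\le C\Theta\ln(e+t)/t^2\le C\Theta r$. Moreover $|\mathbb EX_1|\le2/t$ and $e^{r|X_1X_2|}\le r^{-1/2}$. Taylor's formula then yields

$$\mathbb Ee^{rX_1X_2}-1\le Cr^2+Cr^{5/2}(\mathbb E|X|^3)^2.$$

Splitting at $|X|=\sqrt{\Theta_1}$ shows that $\mathbb E|X|^3\le C\sqrt{\Theta_1}\ln\Theta_1$. Since $r<1/\Theta_1$, (B1) follows.

**Side information.** Theorem 1 of [2] states that, for any centred unit-variance prior, the MI of the off-diagonal rank-one model divided by $N$ tends to

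$$\lambda/4-\sup_{q\ge0}\{\Psi(\lambda q)-\lambda q^2/4\}.$$

By (B1), this equals $\lambda/4$ for $\lambda<c_1/(1+\Theta)$. The diagonal adds at most $NI(x_1;\gamma x_1^2+Z_{11})=o(N)$, as one sees by quantising $\gamma x_1^2$, whose mean tends to zero.

Take $\lambda<\lambda'$ in this range. Let $Y''$ be a further off-diagonal observation of $xx^\top$, with SNR $\lambda'-\lambda$ and fresh noise. For side information $V$ that does not involve this noise, define

$$\omega^2=N^{-2}\sum_{i\ne j}\mathbb E\big(\mathbb E[x_ix_j\mid Y^1,V]\big)^2.$$

We have $I(x;Y''\mid Y^1)=(\lambda'-\lambda)N/4+o(N)$. The Gaussian capacity bound gives $I(x;Y''\mid Y^1,V)\le(\lambda'-\lambda)N(1-\omega^2)/4$. By the chain rule,

$$\omega^2\le\frac{4\,I(V;Y''\mid Y^1)}{(\lambda'-\lambda)N}+o(1). \tag{B2}$$

**Proof of Lemma 2(i).** Let $V$ consist of the independent randomness and the index of the best vector $u$ in the list. The information in (B2) is at most $\ln M$, so $\omega\to0$. As $u$ is a function of $(Y^1,V)$,

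$$\mathbb E(x\cdot u)^2\le N\omega+\mathbb E\max_ix_i^2=o(N).\qquad∎$$

**Proof of Lemma 2(ii).** Take $V=x_J$. Let $\mathcal D$ consist of $x_J$ and the data outside row and column $j$. Let $L_s$ be the likelihood ratio of row $j$ given $(\mathcal D,x_j=s)$, relative to pure noise. Write $\mathbb E_0$ for expectation over $\mathcal D$ and pure noise in row $j$.

Let $R=N^{-1}\sum_{i\ne j}x_i^{(1)}x_i^{(2)}$ be the overlap of two posterior samples given $\mathcal D$. It is bounded, and $\mathbb ER^2\le\omega^2+O(1/N)$ by Jensen's inequality. Uniformly in $s,s'$ in the support,

$$\mathbb E_0L_sL_{s'}=\mathbb E\,e^{\lambda ss'R+\lambda s^2s'^2/(2N)}=1+\lambda ss'\,\mathbb ER+O(\omega^2+1/N). \tag{B3}$$

Put $L=\int L_s\,dP(s)$ and $L^g=\int g(s)L_s\,dP(s)$. The moment conditions on $P$ and $g$ remove the leading terms of (B3). So $\mathbb E_0(L-1)^2$ and $\mathbb E_0(L^g)^2$ are both $O(\omega^2+1/N)$. Hence

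$$\mathbb E\big(\mathbb E[g(x_j)\mid Y^1,x_J]\big)^2=\mathbb E_0\frac{(L^g)^2}L\le2\,\mathbb E_0(L^g)^2+\|g\|_\infty^2\,\mathbb P_0(L<\tfrac12)=O(\omega^2+1/N).$$

It remains to bound $\bar\omega(\lambda)=\limsup_N\omega$. By (B3),

$$I(x_j;Y^1\mid x_J)\le\int(\mathbb E_0L_s^2-1)\,dP(s)=O(\omega+N^{-1/2}).$$

The coordinates of $x$ are i.i.d. By the chain rule, $I(x_J;Y''\mid Y^1)$ is therefore at most $|J|$ times this single-site information, evaluated at SNR $\lambda'$. So (B2) gives $\bar\omega(\lambda)^2\le C\delta\,\bar\omega(\lambda')$.

Apply this twice, with $\lambda<\lambda'<\lambda''$ and $\bar\omega(\lambda'')\le1$. We obtain $\bar\omega(\lambda)^2\le C\delta^{3/2}$. ∎

## Appendix C: Analysis of the growth algorithm

We prove Proposition 1. Recall that the prior is now symmetric.

### 1. Parameters and the filter

Choose $p\in(2,a)$, $s<2p$ and $\epsilon\in(0,1)$ such that

$$s\Big(1-\frac1p\Big)>a+\epsilon,\qquad 2a-4-s\Big(1-\frac2p\Big)+2\epsilon<1-\frac2p,\qquad\epsilon\le\frac{(p-2)^2}{4p}. \tag{C1}$$

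These hold when $(p,s,\epsilon)$ is close enough to $(a,2a,0)$. Put $\ell=\lceil8/\epsilon\rceil$. These choices depend only on $a$. Below, $C$ may depend on $P,\alpha,\lambda$, but not on $k_*$, $y_*$ or the level.

If $y_*$ is large, regular variation gives the following at every level $y$, with $\rho=\bar F(y)$ and $k=k(y)$:

$$\rho\ge y^{-a-\epsilon/2},\qquad P(1.4y\le|X|\le1.6y)\ge\rho/10,\qquad ky^4\ge c\,n\theta\ln y/\ell.$$

Here $c$ is absolute. If $\theta=\infty$, it stands for an arbitrarily large number. Also $k_{j+1}\ge3k_j$ and $y_0=n^{1/a+o(1)}=o(\Delta)$.

Call a vector *admissible* if its squared norm is at most $2M$ and its entries are at most $\Delta$ in modulus. Fix $p_1\in(p,a)$. Over any $M-1$ entries of a row, the sum of $\min(X_{i\nu}^2,\Delta^2)$ has mean $M-o(\Delta^2)$. The sum of the second moments of its terms is $O(M\Delta^{4-p_1})=O(n^{-c}\Delta^4)$.

Sums of non-negative variables have sub-Gaussian lower tails, with the sum of second moments as variance proxy [20]. So, with probability tending to one, all these sums exceed $M-\Delta^2/4$. Also $\max_i|Z_{ii}|/\gamma=o(\Delta^2)$, because $p<4$. On this event every kept row is admissible, and we may add admissibility to the selection rule.

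Fix a column $\mu$, and write a row as $(\xi,w)$, where $\xi$ is its entry in that column. By Chebyshev's inequality and $M\bar F(\Delta)\to0$, a row with $|\xi|\le2y_0$ is kept and admissible with probability $1-o(1)$.

### 2. One stage

A law $\mathbb Q$ on admissible vectors is *clean at level $y$* if

$$\mathbb Q\le\frac{40}\rho P^{\otimes M},\qquad \mathbb Q\big(\xi\notin[y,2y)\big)\le\frac{20\,y^{-s}}\rho.$$

Write $\mathbb Q=\mathbb Q^{\rm t}+\mathbb Q^{\rm f}$ for its *true* and *false* parts, according to whether $\xi\in[y,2y)$. The $w$-marginal of $\mathbb Q^{\rm t}$ is at most $40P^{\otimes(M-1)}$. By (C1), $\mathbb Q^{\rm f}$ has mass at most $20/y$.

The Marcinkiewicz–Zygmund inequality gives $\|v\cdot X_i\|_{L^p}\le C\|v\|$. With Hölder's inequality, for unit $v$ and $q=1,2$,

$$\int|v\cdot x|^q\,d\mathbb Q^{\rm f}\le C\rho^{-1}y^{-s(1-q/p)}. \tag{C2}$$

For $q=1$ the right side is at most $C$.

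Draw $\ell$ groups of $k$ independent samples $(\xi_l,w_l)$ from $\mathbb Q$. Draw independently a test vector $w\sim P^{\otimes(M-1)}$ and standard Gaussians $z_l$. Say that group $g$ *errs* if $w$ is admissible and

$$\Big|\sum_{l\in A^g}(w\cdot w_l+z_l/\gamma)\Big|>ky^2/40.$$

**Lemma 5.** *If $\mathbb Q$ is clean, a given group errs with probability at most $Cy^{-\epsilon}$. All groups err simultaneously with probability at most $Cy^{-2p}$.*

*Proof.* We first discard two exceptional sets of $w$.

The mean $\bar w=\int w_l\,d\mathbb Q$ has norm at most $C$, by the bound on $\mathbb Q^{\rm t}$ and (C2). By Markov's inequality in $L^p$, we have $|w\cdot\bar w|\le y^2/200$ outside a set of probability $Cy^{-2p}$.

Let $\Sigma=\int w_lw_l^\top\,d\mathbb Q^{\rm f}$. Then $\mathrm{Tr}\,\Sigma\le Cn/y$, and (C2) bounds $\|\Sigma\|_{\rm op}$. Talagrand's inequality [20] says that a convex $L$-Lipschitz function of independent variables in $[-\Delta,\Delta]$ exceeds its mean by $CL\Delta\sqrt{\ln n}$ with probability at most $n^{-8}$. Apply it to $\|\Sigma^{1/2}w\|$, with the entries of $w$ truncated at $\Delta$. Outside a set of probability $n^{-8}\le y^{-2p}$, an admissible $w$ satisfies

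$$w^\top\Sigma w\le C\big(\mathrm{Tr}\,\Sigma+\Delta^2\|\Sigma\|_{\rm op}\ln n\big)\le Cky^{4-\epsilon}.$$

The last step uses $ky^4\ge cn$, $y\le n$ and the middle condition in (C1).

Fix an admissible $w$ outside both sets. The groups are now independent. Let $K=n^{(p-2)/(4p)}$, and write $w\cdot w_l=\zeta_l+\zeta_l'$. For a true sample, $\zeta_l$ is the contribution of the entries of $w_l$ of modulus at most $K$. For a false sample, $\zeta_l=0$.

By the last condition in (C1),

$$\mathbb E\zeta_l'^2\le CMK^{2-p}+w^\top\Sigma w\le Cky^{4-\epsilon}.$$

By Chebyshev's inequality, the centred group sum of the $\zeta_l'$ exceeds $ky^2/200$ in modulus with probability at most $Cy^{-\epsilon}$.

Under the product prior, the truncated inner product is a sum of independent symmetric terms. They are bounded by $\Delta K$ and have total variance at most $2M$. Hence, for $|t|\le1/(\Delta K)$,

$$\mathbb E\cosh(t\zeta_l)\le1+40(e^{2t^2M}-1)\le e^{80t^2M}.$$

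Symmetrisation gives $\mathbb Ee^{t(\zeta_l-\mathbb E\zeta_l)}\le e^{320t^2M}$ on half of this range. So the centred group sum of the $\zeta_l$ exceeds $ky^2/200$ in modulus with probability at most

$$2\exp\Big(-c\min\Big\{\frac{ky^4}M,\frac{ky^2}{\Delta K}\Big\}\Big),$$

with $c$ absolute. The second term in the minimum is at least a positive power of $n$, because $ky^2\ge c\sqrt n$ and $\Delta K=n^{(p+2)/(4p)}$. The Gaussian sum exceeds the same threshold with probability at most $2\exp(-c\gamma^2ky^4)$.

The remaining two exponents, $cky^4/M$ and $c\gamma^2ky^4$, are at least

$$\frac{c\,\theta\ln y}{\ell(\alpha+1/\lambda)}\ge\epsilon\ln y,$$

provided $C_0$ is large enough. This $C_0$ can be taken absolute, since a finite $\theta$ forces $a=4$.

Given $w$, each group thus errs with probability at most $Cy^{-\epsilon}$. All of them err with probability at most $Cy^{-\epsilon\ell}\le Cy^{-8}$. Adding the two exceptional sets proves the lemma. ∎

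Choose $b$ on the grid within $0.01$ of $y^{-1}\int\xi\,d\mathbb Q^{\rm t}$. Call the sampled groups *good* if the following three properties hold.

- Each group satisfies $\sum_l\xi_l/(kby)\in[0.95,1.05]$.
- Given the groups, all of them err with probability at most $y^{-s}$.
- Given the groups, at least one errs with probability at most $1/10$.

For the first property, apply Chebyshev's inequality to the true samples, and Markov's inequality with (C2) to the false ones. For the other two, apply Markov's inequality to Lemma 5. The groups are therefore good with probability at least $1-C(k^{-1}+y^{-c})$.

Suppose the groups are good, and put $y'=y/2$. For an admissible test row, a group that does not err gives

$$|\hat\xi^g-\xi|\le0.05\,|\xi|+0.05\,y'.$$

This has two consequences:

- **(S1)** A row selected with sign $\sigma$ has $\sigma\xi\in[y',2y')$, unless all groups err.
- **(S2)** A kept admissible row with $|\xi|\in[1.4y',1.6y']$ passes the test if no group errs.

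### 3. Induction over the levels

We follow one particular run. Its seed consists of the kept admissible rows with $|\xi|\in[y_0,2y_0)$, signed by $\xi$. Each $b_j$ is chosen as above. Write $\rho_j=\bar F(y_j)$.

Call stage $j$ *successful* if it selects between $\ell k_j$ and $8n\rho_j$ rows and its groups are good. Suppose that all stages before $j$ are successful.

Submit a fresh test row, with fresh noise, to the rules of stages $0,\dots,j$. Let $\tau_j$ be the probability that it is first selected at stage $j$. Let $\mathbb Q_j$ be the law of the signed row given this event.

The error events do not involve $\xi$, and the intervals $[y_i,2y_i)$ are disjoint. By (S1), the test row is selected at some stage with probability at most $\sum_i(\rho_i+y_i^{-s})\le1/2$. By (S1) and (S2), given $|\xi|\in[1.4y_j,1.6y_j]$, it is first selected at stage $j$ with probability at least

$$1-\tfrac1{10}-\sum_iy_i^{-s}-o(1)\ge\tfrac12.$$

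Therefore $\rho_j/20\le\tau_j\le2\rho_j$. Symmetry of the prior gives $\mathbb Q_j\le2P^{\otimes M}/\tau_j$, and (S1) bounds its false mass by $y_j^{-s}/\tau_j$. So $\mathbb Q_j$ is clean at level $y_j$.

Now condition on the identities, signs and vectors of the rows selected before stage $j$. Each decision about a remaining row uses only this history, the row's own vector, and noise entries used in no other row's decision. By induction, the remaining rows are therefore i.i.d. copies of the test row, conditioned on not having been selected.

At least $n-8n\sum_i\rho_i\ge n/2$ rows remain. The number selected at stage $j$ is thus binomial, with mean between $n\rho_j/40$ and $4n\rho_j$. Given their identities, the selected signed rows are i.i.d. with law $\mathbb Q_j$. By Chebyshev's inequality and the preceding subsection, stage $j$ fails with probability at most $C(k_j^{-1}+y_j^{-c})$.

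These bounds sum to at most $C(k_*^{-1}+y_*^{-c})$, which is below $1/5$ for large $k_*$ and $y_*$. If every stage is successful and the filter event holds, this run is among those of Algorithm 1. Its output satisfies

$$u\cdot X_\mu\ge0.95\,y_*\sqrt{k(y_*)}\ge\kappa\sqrt N.$$

This happens with probability at least $4/5-o(1)$, which proves Proposition 1. ∎
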